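# Characters of normalizers of Levi subgroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every irreducible character of a Levi subgroup of a finite reductive group, split or not, extends to its stabilizer in the normalizer, and that the same holds for Brauer characters. The method is to adapt Dwyer and Wilkerson's description of the normalizer of a torus to Levi subgroups, and then to build the extensions one orbit of roots at a time.

## 1 Introduction

Suppose that $\mathbf G$ is a connected reductive group defined over a finite field of characteristic $p$, with Frobenius map $F$. Let $\mathbf L$ be an $F$-stable Levi complement in a parabolic subgroup, which need not itself be $F$-stable. Write $G=\mathbf G^F$, $L=\mathbf L^F$ and $N=N_G(\mathbf L)$. There is an exact sequence
$$1\to L\to N\to W_G(\mathbf L)\to 1 \tag{1.1}$$
whose right-hand term is the *relative Weyl group*. An irreducible character $\lambda$ of $L$, with stabilizer $N_\lambda$, determines a class in $H^2(N_\lambda/L;\mathbb C^\times)$ which vanishes exactly when $\lambda$ extends to $N_\lambda$. In that case the characters of $N$ above $\lambda$ are indexed by those of $N_\lambda/L$. We use an idea of Dwyer and Wilkerson [DW] to show that the class always vanishes.

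For split $\mathbf L$ and cuspidal $\lambda$, the vanishing was conjectured by Howlett and Lehrer [HL] and proved by Lusztig [L1] and Geck [Ge]. Späth [S1, S2] treated the centralizers of Sylow $d$-tori in simple simply connected groups, case by case, in her work on the McKay conjecture. The counting conjectures for blocks call for the same property for all $d$-split Levi subgroups, at least for $d$-cuspidal $\lambda$. Under the name *maximal extendibility* it is a hypothesis in Rossi's work on generalized Harish-Chandra series [R]; see [KM] for background. It has been verified for $d$-split Levi subgroups in type A [BS] and in type C [CSS, Br]. Kaletha [Ka] has dealt with nonsingular characters of arbitrary maximal tori. To our knowledge the general case has remained open, even for $d$-cuspidal characters.

**1.2 Ordinary characters.** Our main result makes no assumption on the type or center of $\mathbf G$, on the field, or on $\mathbf L$ and $\lambda$.

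**1.3 Theorem** (See Section 6). *Every irreducible character of $L$ extends to its stabilizer in $N$.*

For applications one also needs to control automorphisms. Let $E$ be the group of field and graph automorphisms described in 1.11, and let $\hat N$ be the stabilizer of $\mathbf L$ in $G\rtimes E$. The group $L_{\rm ad}=(\mathbf L/Z(\mathbf L))^F$ acts on $L$ by inner and diagonal automorphisms. Let $\mathbf G_{\rm sc}$ be the simply connected cover of the derived group of $\mathbf G$.

**1.4 Theorem** (See Section 6). *There is an $\hat N$-stable set $\mathcal X$ of representatives for the $L_{\rm ad}$-orbits in $\operatorname{Irr}(L)$, and for each $\lambda\in\mathcal X$ an extension $\Lambda(\lambda)$ of $\lambda$ to $\hat N_\lambda$, with the following properties.*

1. *The assignment $\Lambda$ is $\hat N$-equivariant.*
2. *If $\mu$ is a linear character of $G$ which is trivial on the image of $\mathbf G_{\rm sc}^F$, and $\lambda\in\mathcal X$, then $\mu\lambda\in\mathcal X$, and $\Lambda(\mu\lambda)$ agrees with $\mu\Lambda(\lambda)$ on $N_\lambda$.*

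If $Z(\mathbf G)$ is connected, then $L$ maps onto $L_{\rm ad}$ and $\mathcal X$ is all of $\operatorname{Irr}(L)$.

**1.5 Modular characters.** Let $\ell$ be a prime and $\kappa$ an algebraic closure of $\mathbb F_\ell$. Because Theorem 1.3 applies to all characters, and not only to cuspidal ones, it can be reduced modulo $\ell$.

**1.6 Theorem** (See Lemma 7.1). *Every simple $\kappa L$-module extends to its stabilizer in $N$.*

Geck, Hiss and Malle [GHM] generalized the Howlett–Lehrer theorem to cuspidal $\kappa L$-modules for $\ell\ne p$. Their description of the endomorphism algebra involves the factor set of a projective extension of the module to its stabilizer. By Theorem 1.6 this factor set is always a coboundary. There is also a consequence for blocks.

**1.7 Corollary** (See Section 7). *Suppose that the derived group of $\mathbf G$ is simply connected and that $\ell\neq p$ is good for $\mathbf G$. Let $b$ be a block of $\kappa G$ with abelian defect group $Q$ and inertial quotient $Y$. Then the Brauer correspondent of $b$ is Morita equivalent to the untwisted group algebra $\kappa[Q\rtimes Y]$.*

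**1.8 The method.** Building on work of Tits [T], Dwyer and Wilkerson obtain the normalizer of a maximal torus from a *reflection extension* of the Weyl group by the permutation module on its reflections. The normalizer is the image of this extension under a map from the permutation module to the torus. By Shapiro's lemma and the multiplicative transfer, the restriction of the extension to a subgroup can then be studied one orbit of reflections at a time [DW, Sections 3 and 10]. A similar decomposition by orbits of roots appears in the work of Langlands and Shelstad [LS, Section 2].

We make two changes. Roots are replaced by relative roots, so that the permutation module maps to the center of $\mathbf L$. The permutation module is also replaced by a torus, so that Lang's theorem applies. The result is a group $M$ and a surjection $L\rtimes M\to\hat N$, in which $M$ acts on $L$ by pinned automorphisms. The extension problem for $M$ is solved by transfer from single orbits. The extension problem for pinned automorphisms reduces to the theorem $A(\infty)$ of Cabanes and Späth.

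**1.9 Remark.** The deep inputs are $A(\infty)$ and Lusztig's multiplicity one theorem (Theorems 5.1 and 5.3). Neither is needed when $\mathbf L$ is a torus, and there the argument uses no case analysis. We do not address the other parts of the inductive Alperin–McKay condition.

**1.10 Organization of the paper.** Section 2 recalls Tits' representatives for elements of the Weyl group and puts $\mathbf L$ in standard position. Section 3 constructs the relative reflection extension, and Section 4 solves the extension problem for it. Section 5 deals with pinned automorphisms. These results are combined in Section 6 to prove Theorems 1.3 and 1.4. The modular statements depend on a lemma about finite groups, which is proved in Section 7.

**1.11 Notation and terminology.** Algebraic groups are written in boldface and identified with their points over $k=\overline{\mathbb F}_p$. A subscript denotes a stabilizer. A *pinning* of $\mathbf G$ consists of a maximal torus $\mathbf T$, a base $\Delta$ of the root system $\Phi$, and parametrizations $x_\alpha$ of the root subgroups for $\alpha\in\Delta$. It determines a bijective endomorphism $\varphi$ of $\mathbf G$ with $\varphi(t)=t^p$ for $t\in\mathbf T$ and $\varphi(x_\alpha(u))=x_\alpha(u^p)$.

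Let $D$ be a finite group of algebraic automorphisms of $\mathbf G$ which preserve $\mathbf T$ and permute the $x_\alpha$. Put $\mathcal E=D\times\langle\varphi\rangle$, with second factor infinite cyclic. This acts on the abstract group $\mathbf G$. The pinning and $D$ can be chosen so that $F=\delta\varphi^f$ with $\delta\in D$ and $f>0$, and we fix any such choice. (The Suzuki and Ree groups are thus not considered.) Set $E=C_{\mathcal E}(F)/\langle F\rangle$, so that
$$G\rtimes E=C_{\mathbf G\rtimes\mathcal E}(F)/\langle F\rangle .$$

We use Lang's theorem in the following form. If conjugation by an element $y$ induces a Frobenius map on a connected group $\mathbf H$, then all elements of the coset $\mathbf Hy$ are conjugate under $\mathbf H$.

## 2 Tits representatives

In this section we record two properties of Tits' lifts of Weyl group elements, and use the lifts to describe $\hat N$.

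Let $W$ be the Weyl group of $\mathbf T$ and put $\Omega=W\rtimes\mathcal E$. This group permutes the roots, with $\varphi$ acting trivially. The *degree* $|\omega|$ of $\omega\in\Omega$ is the exponent of $\varphi$ in $\omega$.

For $\alpha\in\Delta$, let $n_\alpha$ be the representative of the reflection $s_\alpha$ determined by $x_\alpha(1)$. If $w=s_{\alpha_1}\cdots s_{\alpha_r}$ is a reduced expression, then $\dot w=n_{\alpha_1}\cdots n_{\alpha_r}$ depends only on $w$ [T]. For $\omega=we$ with $e\in\mathcal E$, put $\dot\omega=\dot we\in\mathbf G\rtimes\mathcal E$.

**2.1 Lemma** (Tits). *Let $\omega,\omega'\in\Omega$ and $\omega''=\omega\omega'$.*

1. *We have $\dot\omega\dot\omega'=\big(\prod\alpha^\vee(-1)\big)\,\dot\omega''$, where $\alpha$ runs over the positive roots with $\omega^{-1}\alpha<0$ and $\omega''^{-1}\alpha>0$.*
2. *If $\alpha$ and $\omega\alpha$ are both simple, then $\dot\omega\, x_\alpha(u)\,\dot\omega^{-1}=x_{\omega\alpha}(u^{p^{|\omega|}})$.*

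*Proof.* The group $\mathcal E$ preserves the positive roots and permutes the $n_\alpha$, so we may assume that $\omega=w$ and $\omega'=w'$ lie in $W$.

Part (1) is [LS, Lemma 2.1.A]. It can be read off from the model in [DW, Section 4] as follows. Let $\Sigma$ be the set of reflections. The subgroup of $\mathbb Z[\Sigma]\rtimes W$ generated by the pairs $(s_\alpha,s_\alpha)$, $\alpha\in\Delta$, maps to $\mathbf G$. This map sends the generators to the $n_\alpha$, and sends $2s_\alpha$ to $\alpha^\vee(-1)$ for every root $\alpha$. A reduced word for $w$ gives the pair $(i(w),w)$, where $i(w)$ is the sum of the $s_\alpha$ with $\alpha>0>w^{-1}\alpha$. Finally, $i(w)+w\,i(w')-i(ww')$ is twice the sum of the reflections in the roots listed in (1).

For (2) we may pass to $\mathbf G_{\rm sc}$. Let $\beta=w\alpha$. The element $ws_\alpha=s_\beta w$ is longer than $w$, so $\dot wn_\alpha\dot w^{-1}=n_\beta$. If $\dot wx_\alpha(u)\dot w^{-1}=x_\beta(cu)$, then $\dot wn_\alpha\dot w^{-1}=\beta^\vee(c)n_\beta$. Since $\beta^\vee$ is injective, $c=1$. ∎

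**2.2 Standard position.** Write $\mathbf L=g\mathbf L_Ig^{-1}$, where $\mathbf L_I$ is the standard Levi subgroup with simple roots $I\subset\Delta$. Let $\Omega_I$ be the stabilizer of $I$ in $\Omega$. An element of $\mathbf G\rtimes\mathcal E$ which normalizes $\mathbf L_I$ can be multiplied by an element of $\mathbf L_I$ so as to preserve $\mathbf T$ and $I$. The normalizer $\hat{\mathbf N}$ of $\mathbf L_I$ in $\mathbf G\rtimes\mathcal E$ is therefore the disjoint union of the cosets $\mathbf L_I\dot\omega$, $\omega\in\Omega_I$.

In particular $g^{-1}Fg\in\mathbf L_I\dot\omega_0$ for some $\omega_0\in\Omega_I$ of degree $f$. By Lang's theorem we can adjust $g$ so that $g^{-1}Fg=\dot\omega_0$. We now conjugate everything by $g$ and change notation. From here on,
$$\mathbf L=\mathbf L_I,\qquad F=\dot\omega_0,\qquad \hat N=C_{\hat{\mathbf N}}(F)/\langle F\rangle .$$
The kernel of the natural map from $\hat N$ to the finite group
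$$\Gamma=C_{\Omega_I}(\omega_0)/\langle\omega_0\rangle$$
is $L$. The subgroup $N$ consists of the elements of $\hat N$ which have a representative in $\mathbf G$.

## 3 The relative reflection extension

In this section we construct an extension $\mathbf M$ of $\Omega_I$ by a torus, and show that $\hat N$ can be recovered from it.

**3.1 Relative roots.** Let $R$ be the set of nonzero images of roots in $\mathbb Z\Phi/\mathbb ZI$. All the roots above a given $a\in R$ have the same sign, which we call the sign of $a$. The group $\Omega_I$ acts on $R$, commuting with $a\mapsto-a$. Put
$$a^\vee=\sum_{\alpha\mapsto a}\alpha^\vee .$$
Each reflection $s_\beta$ with $\beta\in I$ permutes the roots above $a$, and so fixes $a^\vee$. Hence $\langle\beta,a^\vee\rangle=0$, and the cocharacter $a^\vee$ takes values in $Z(\mathbf L)$. Clearly $(-a)^\vee=-a^\vee$, and
$$\dot\omega\,a^\vee(u)\,\dot\omega^{-1}=(\omega a)^\vee(u^{p^{|\omega|}})\qquad(\omega\in\Omega_I). \tag{3.2}$$

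**3.3 The extension.** Let $V$ be the $k$-vector space with basis $\{e_a\}_{a\in R}$. Give it the alternating form with $\langle e_a,e_{-a}\rangle=1$ for $a>0$, and $\langle e_a,e_b\rangle=0$ for $b\ne-a$. Say that an additive bijection $m$ of $V$ is *symplectic of degree $j$* if
$$m(uv)=u^{p^j}m(v),\qquad \langle mv,mv'\rangle=\langle v,v'\rangle^{p^j}$$
for all $u\in k$ and $v,v'\in V$.

**3.4 Definition.** The *relative reflection extension* $\mathbf M$ is the group of pairs $(m,\omega)$ in which $\omega\in\Omega_I$, the map $m$ is symplectic of degree $|\omega|$, and $m(ke_a)=ke_{\omega a}$ for all $a\in R$.

The kernel of $\mathbf M\to\Omega_I$ is the diagonal torus
$$\mathbf S=\{s\colon R\to k^\times\mid s(-a)=s(a)^{-1}\}.$$
Each $\omega\in\Omega_I$ has a lift $[\omega]\in\mathbf M$, given by
$$[\omega]e_a=\begin{cases}-e_{\omega a}&\text{if }a>0>\omega a,\\ \phantom{-}e_{\omega a}&\text{otherwise.}\end{cases} \tag{3.5}$$
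Define $\pi\colon\mathbf S\to Z(\mathbf L)$ by $\pi(s)=\prod_{a>0}a^\vee(s(a))$.

**3.6 Proposition.** *The formula $\pi(s[\omega])=\pi(s)\dot\omega$ defines a homomorphism $\pi\colon\mathbf M\to\hat{\mathbf N}$.*

*Proof.* Conjugation by $[\omega]$ carries $s\in\mathbf S$ to the function $\omega a\mapsto s(a)^{p^{|\omega|}}$. The factor $a^\vee(s(a))$ is unchanged when $a$ is replaced by $-a$. So (3.2) gives $\pi([\omega]s[\omega]^{-1})=\dot\omega\pi(s)\dot\omega^{-1}$.

It remains to compare factor sets. Let $\omega''=\omega\omega'$ and write $[\omega][\omega']=c\,[\omega'']$ with $c\in\mathbf S$. By (3.5), $c(a)=-1$ if the signs of $\omega''^{-1}a$, $\omega^{-1}a$, $a$ alternate, and $c(a)=1$ otherwise. Hence $\pi(c)$ is the product of the elements $\alpha^\vee(-1)$ over the positive roots $\alpha\notin\mathbb ZI$ with $\omega^{-1}\alpha<0$ and $\omega''^{-1}\alpha>0$. No positive root in $\mathbb ZI$ has $\omega^{-1}\alpha<0$, because $\omega$ preserves $I$. Thus $\pi(c)$ is the product in Lemma 2.1(1). ∎

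**3.7 Remark.** Suppose that $I$ is empty and $p$ is odd. Then the elements of order at most two in $\mathbf S$, together with the $[w]$ for $w\in W$, generate the reduction modulo $2$ of the reflection extension of [DW]. The elements $a^\vee(-1)$ correspond to what are there called the *markings*.

**3.8 Fixed points.** Put $\tilde F=[\omega_0]$, so that $\pi(\tilde F)=F$. Define
$$S=C_{\mathbf S}(\tilde F),\qquad M=C_{\mathbf M}(\tilde F)/\langle\tilde F\rangle .$$
Then $\pi$ induces a map $M\to\hat N$ over $\Gamma$, which takes $S$ into $Z(\mathbf L)^F$.

Since $\pi(\mathbf S)$ is central in $\mathbf L$, conjugation by the elements $\dot\omega$ defines an action of $\Omega_I$ on $\mathbf L$. By Lemma 2.1(2) this action respects the pinning of $\mathbf L$. The element $\omega_0$ acts as $F$, so we obtain an action of $\Gamma$, and hence of $M$, on $L$.

**3.9 Proposition.** *The sequence $1\to S\to M\to\Gamma\to1$ is exact. The map*
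$$L\rtimes M\to\hat N,\qquad (l,m)\mapsto l\,\pi(m),$$
*is a surjective homomorphism with kernel $\{(\pi(s)^{-1},s)\mid s\in S\}$.*

*Proof.* If $\omega\in\Omega_I$ commutes with $\omega_0$, then $[\omega]\tilde F[\omega]^{-1}\in\mathbf S\tilde F$. Conjugation by $\tilde F$ is a Frobenius map on the torus $\mathbf S$, so by Lang's theorem some element of $\mathbf S[\omega]$ commutes with $\tilde F$. Therefore $M\to\Gamma$ is onto, and its kernel is evidently $S$. The second statement follows because $L$ is the kernel of $\hat N\to\Gamma$. ∎

## 4 Characters of the reflection extension

In this section we prove the analog of Theorem 1.3 for $M$.

**4.1 Proposition.** *Every linear character $\theta$ of $S$ extends to $M_\theta$.*

By an *orbit* we mean an orbit in $R$ of the abelian group generated by $\omega_0$ and $-1$. For an orbit $O$, let $V_O$ be the span of $\{e_a\}_{a\in O}$, and let $S_O$ be the group of diagonal symplectic maps of $V_O$ which commute with $\tilde F$. Then $S=\prod_OS_O$. Correspondingly $\theta=\prod_O\theta_O$, where $\theta_O$ factors through $S_O$.

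Let $K=M_\theta$. This group permutes the orbits, and $x\in K$ carries $\theta_O$ to $\theta_{xO}$.

**4.2 Lemma.** *For each orbit $O$, the character $\theta_O$ of $S$ extends to a linear character $\chi_O$ of $K_O$.*

*Proof of Proposition 4.1 (given Lemma 4.2).* Compose $\chi_O$ with the transfer from $K$ to the abelianization of $K_O$. This gives a linear character of $K$. Since $S$ is normal in $K$ and contained in $K_O$, its value at $s\in S$ is
$$\prod_{x\in K/K_O}\theta_O(x^{-1}sx)=\prod_{x\in K/K_O}\theta_{xO}(s).$$
Take the product of these characters, with $O$ running over representatives for the action of $K$ on the set of orbits. The result restricts to $\theta$. ∎

*Proof of Lemma 4.2.* Let $J$ be the linear symplectic map of $V$ with $Je_a=-e_{-a}$ and $Je_{-a}=e_a$ for $a>0$. In each plane $ke_a+ke_{-a}$ use the basis which lists the vector with positive index first. By (3.5), $\tilde F$ carries each such plane to another one, with matrix either the identity or the matrix of $J$. These matrices have entries in $\mathbb F_p$, and $[\varphi]$ fixes every $e_a$. It follows that $\tilde F$, $J$ and $[\varphi]$ commute with one another. Their restrictions to $V_O$ generate an abelian group $A$, which normalizes $S_O$.

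We claim that if $m\in C_{\mathbf M}(\tilde F)$ stabilizes $O$, then its restriction to $V_O$ lies in $S_OA$. Fix $a\in O$. The group $A$ is transitive on the lines $ke_b$, $b\in O$, and $[\varphi]$ has degree one and fixes each line. So there is $x\in A$ with the same degree as $m$ and with $x(ke_a)=m(ke_a)$. The map $x^{-1}m$ of $V_O$ is linear and symplectic, and it commutes with $\tilde F$. The permutation of $O$ which it induces fixes $a$ and commutes with $\omega_0$ and $-1$, and is therefore the identity. Hence $x^{-1}m\in S_O$, as claimed.

Let $A'$ be the stabilizer of $\theta_O$ in $A$. It contains $\tilde F$. No nonzero power of $\tilde F$ is linear, so $A'\cap S_O$ and $\langle\tilde F\rangle$ generate their direct product in $A'$. Since $A'$ is abelian and $\mathbb C^\times$ is divisible, there is a character $\eta$ of $A'$ which agrees with $\theta_O$ on $A'\cap S_O$ and has $\eta(\tilde F)=1$. The formula
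$$sx\mapsto\theta_O(s)\eta(x)\qquad(s\in S_O,\ x\in A')$$
then defines a linear character of $S_OA'$.

By the claim, restriction to $V_O$ maps the preimage of $K_O$ in $C_{\mathbf M}(\tilde F)$ into $S_OA'$. Pull back the character just constructed. The result is trivial on $\tilde F$, and so descends to the required character of $K_O$. ∎

## 5 Pinned automorphisms

In this section we show that each $L_{\rm ad}$-orbit in $\operatorname{Irr}(L)$ contains a character $\lambda$ which extends to the semidirect product $L\rtimes\Gamma_\lambda$.

Let $\mathbf H$ be a pinned, simply connected semisimple group, and let $\mathcal E(\mathbf H)$ be the product of its full group of pinned automorphisms with $\langle\varphi\rangle$. Let $F\in\mathcal E(\mathbf H)$ have positive degree, and put
$$H=\mathbf H^F,\qquad E(H)=C_{\mathcal E(\mathbf H)}(F)/\langle F\rangle .$$
A *good transversal* is an $E(H)$-stable set of representatives for the $H_{\rm ad}$-orbits in $\operatorname{Irr}(H)$, each member $\chi$ of which extends to $H\rtimes E(H)_\chi$. The following is the statement known as $A(\infty)$.

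**5.1 Theorem** (Cabanes–Späth [CS1, CS2, CS3], Späth [S3, Theorem A]). *If $\mathbf H$ is simple, then a good transversal exists.*

The few groups $H$ which are not quasisimple can be checked directly. For $\mathrm{SL}_2(2)$, $\mathrm{SL}_2(3)$, $\mathrm{Sp}_4(2)$ and $G_2(2)$, the group $E(H)$ is trivial. For $\mathrm{SU}_3(2)$ it has order two, and the $H_{\rm ad}$-orbits have odd length.

**5.2 Lemma.** *A good transversal exists for every $\mathbf H$ as above.*

*Proof.* Suppose first that $F$ permutes the simple factors $\mathbf H_1,\dots,\mathbf H_r$ transitively. Projection identifies $H$ with $\mathbf H_1^{F^r}$, and likewise for the adjoint groups. Every element of $E(H)$ has a representative which stabilizes $\mathbf H_1$, unique up to a power of $F^r$. So $E(H)$ acts through $E(\mathbf H_1^{F^r})$, and Theorem 5.1 applies.

In general $H=\prod_jH_j$, where $j$ runs over the $F$-orbits of simple factors, and $E(H)$ permutes the $H_j$. Choose a good transversal for one index in each $E(H)$-orbit, and transport it to the other indices in that orbit. The products $\chi=\prod_j\chi_j$ of members of these transversals form an $E(H)$-stable transversal for $H$.

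For such a $\chi$, let $K=E(H)_\chi$. The character $\chi_j$, viewed as a character of $H$, extends to $H\rtimes K_j$. Tensor induction of this extension to $H\rtimes K$ gives an extension of $\prod_{i\in Kj}\chi_i$. The product over the $K$-orbits of indices extends $\chi$. ∎

Let $\mathbf L_{\rm sc}$ be the simply connected cover of the derived group of $\mathbf L$, with the induced pinning, and put $L_{\rm sc}=\mathbf L_{\rm sc}^F$. By Lemma 2.1(2), the action of $\Omega_I$ on $\mathbf L$ lifts to a homomorphism $\Omega_I\to\mathcal E(\mathbf L_{\rm sc})$. Hence $\Gamma$ acts on $L_{\rm sc}$ through $E(L_{\rm sc})$. The map $L_{\rm sc}\to L$ is equivariant for both $\Gamma$ and $L_{\rm ad}$.

**5.3 Theorem** (Lusztig [L2]). *The sum of the characters in an $L_{\rm ad}$-orbit in $\operatorname{Irr}(L)$ pulls back to the sum of the characters in an $L_{\rm ad}$-orbit in $\operatorname{Irr}(L_{\rm sc})$, each with multiplicity one.*

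The theorem is usually stated in the form that restriction along a regular embedding is multiplicity free. To obtain the version above, choose a regular embedding $\mathbf L\subset\tilde{\mathbf L}$, and then a central extension $\mathbf L'$ of $\tilde{\mathbf L}$ by a torus, with simply connected derived group [GM, Section 1.7]. Now $\mathbf L_{\rm sc}\subset\mathbf L'$ is a regular embedding. Apply the usual statement and Clifford's theorem to an irreducible character of $\tilde{\mathbf L}^F$ above the given orbit, inflated to $\mathbf L'^F$.

**5.4 The set $\mathcal X$.** Fix a good transversal $\mathcal X_{\rm sc}$ for $L_{\rm sc}$. For each $\chi\in\mathcal X_{\rm sc}$ choose an extension $\chi^\sharp$ to $L_{\rm sc}\rtimes\Gamma_\chi$. By making the choice on orbit representatives and conjugating, we arrange that $\chi\mapsto\chi^\sharp$ is $\Gamma$-equivariant.

Let $\mathcal X$ be the set of $\lambda\in\operatorname{Irr}(L)$ whose pullback to $L_{\rm sc}$ contains a member $\lambda_0$ of $\mathcal X_{\rm sc}$. By Theorem 5.3, $\mathcal X$ meets each $L_{\rm ad}$-orbit exactly once, and $\lambda_0$ is unique and has multiplicity one. The set $\mathcal X$ is $\Gamma$-stable, and the uniqueness of $\lambda_0$ shows that $\Gamma_\lambda\subset\Gamma_{\lambda_0}$.

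**5.5 Proposition.** *Let $\rho\colon L\to\mathrm{GL}(U)$ afford $\lambda\in\mathcal X$, and let $U_0\subset U$ be the $\lambda_0$-isotypic subspace. Then $\rho$ has a unique extension $\rho^\sharp$ to $L\rtimes\Gamma_\lambda$ for which $L_{\rm sc}\rtimes\Gamma_\lambda$ acts on $U_0$ by the restriction of $\lambda_0^\sharp$.*

*Proof.* The action of $L_{\rm sc}$ on $U_0$ is irreducible, so it has a unique extension $\rho_0^\sharp$ with character $\lambda_0^\sharp$. For $\gamma\in\Gamma_\lambda$ there is an operator $P_\gamma$, unique up to a scalar, with
$$P_\gamma\,\rho(l)\,P_\gamma^{-1}=\rho(\gamma(l))\qquad(l\in L).$$
Since $\gamma$ fixes $\lambda_0$, this operator preserves $U_0$. By Schur's lemma it acts there as a multiple of $\rho_0^\sharp(\gamma)$. Scale $P_\gamma$ so that the multiple is $1$. Then $P_\gamma P_{\gamma'}$ and $P_{\gamma\gamma'}$ are proportional and agree on $U_0$, so they are equal. ∎

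## 6 The normalizer

In this section we combine the two kinds of extension by means of Proposition 3.9.

*Proof of Theorem 1.4.* Take $\mathcal X$ as in 5.4. It is $\hat N$-stable, because $\hat N=L\,\pi(M)$ acts on $\operatorname{Irr}(L)$ through $\Gamma$. Using Proposition 4.1, choose for each linear character $\theta$ of $S$ an extension $\theta^\sharp$ to $M_\theta$. As before, we can make this choice $M$-equivariant.

Let $\rho$ afford $\lambda\in\mathcal X$. The group $\pi(S)$ is central in $L$, so there is a linear character $\theta$ of $S$ such that $\rho(\pi(s))$ is the scalar $\theta(s)$. The preimage $M_\lambda$ of $\Gamma_\lambda$ in $M$ fixes $\theta$. Write $\bar m$ for the image of $m\in M$ in $\Gamma$. Then
$$(l,m)\mapsto\theta^\sharp(m)\,\rho^\sharp(l,\bar m) \tag{6.1}$$
is a representation of $L\rtimes M_\lambda$ which extends $\rho$. For $s\in S$ it sends $(\pi(s)^{-1},s)$ to $\theta(s)\rho(\pi(s))^{-1}=1$. By Proposition 3.9 it descends to $L\,\pi(M_\lambda)=\hat N_\lambda$. Let $\Lambda(\lambda)$ be its character.

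The only choices made were the maps $\chi\mapsto\chi^\sharp$ and $\theta\mapsto\theta^\sharp$, and both are $M$-equivariant. This gives (1).

For (2), note that $\mathbf M$ and $\tilde F$ depend only on the action of $\Omega_I$ on the root system, on the degree function, and on $\omega_0$. The construction of Section 3 applies equally to $\mathbf G_{\rm sc}$, and so $\pi$ factors through $\mathbf G_{\rm sc}\rtimes\mathcal E$. It follows that whenever $\pi(m)$ lies in $N$, it lies in the image of $\mathbf G_{\rm sc}^F$, and so $\mu(\pi(m))=1$. The character $\mu$ is also trivial on the image of $L_{\rm sc}$.

Therefore $\mu\rho$ gives rise to the same $\lambda_0$, $U_0$ and $\theta$ as $\rho$ does. In particular $\mu\lambda\in\mathcal X$. Since $\mu$ is $N$-invariant, we have $N_{\mu\lambda}=N_\lambda$, and for $\gamma\in N_\lambda/L$ the normalized operators $P_\gamma$ for $\rho$ and for $\mu\rho$ coincide. Now (2) follows from (6.1). ∎

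*Proof of Theorem 1.3.* For $\lambda\in\mathcal X$, restrict $\Lambda(\lambda)$ to $N_\lambda$. Every character of $L$ is $L_{\rm ad}$-conjugate to one in $\mathcal X$. So it suffices to show that the automorphism of $L$ given by any $x\in L_{\rm ad}$ extends to an automorphism of $N$.

Lift $x$ to $y\in\mathbf L$, so that $y^{-1}F(y)\in Z(\mathbf L)$. Since $\mathbb Z\Phi/\mathbb ZI$ is torsion free, $Z(\mathbf L)=Z(\mathbf G)Z(\mathbf L)^\circ$. By Lang's theorem in $Z(\mathbf L)^\circ$, we can choose the lift so that $y^{-1}F(y)\in Z(\mathbf G)$. Conjugation by $y$ is then an automorphism of $\mathbf G$ which commutes with $F$ and preserves $\mathbf L$. It therefore preserves $N$. ∎

**6.2 Remark.** The extensions cannot in general be chosen equivariantly for diagonal automorphisms. Take $G=\mathrm{SL}_2(q)$ with $q$ odd, $L$ the split torus, and $\lambda$ the character of order two. A noninner diagonal automorphism fixes $\lambda$ and sends $n_\alpha$ to $\alpha^\vee(u)n_\alpha$ with $u$ a nonsquare. It thus exchanges the two extensions of $\lambda$ to $N$.

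## 7 A reduction lemma

In this section we pass from characteristic zero to characteristic $\ell$. Theorem 1.6 follows from Theorem 1.3 and the next lemma.

**7.1 Lemma.** *Let $L$ be a normal subgroup of an arbitrary finite group $N$. If every ordinary irreducible character of $L$ extends to its stabilizer in $N$, then so does every simple $\kappa L$-module.*

*Proof.* Let $X$ be a simple $\kappa L$-module with Brauer character $\psi$, and let $c\in H^2(N_\psi/L;\kappa^\times)$ be the obstruction to extending $X$. It is enough to show that $c$ restricts to zero on a Sylow $r$-subgroup $P/L$ of $N_\psi/L$, for every prime $r$. Call this restriction $c_P$. Its order is a power of $r$.

The function $x\mapsto\psi(x_{\ell'})$, where $x_{\ell'}$ is the $\ell$-regular part of $x$, is a virtual character $\sum a_\chi\chi$ of $L$ [Se, Section 18.4]. It is $P$-invariant, and it agrees with $\psi$ on $\ell$-regular elements. In terms of decomposition numbers this gives
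$$\sum_{\chi\in\operatorname{Irr}(L)}a_\chi\,d_{\chi\psi}=1 .$$
The summands are integers and are constant on the orbits of the $r$-group $P/L$. Hence there is a $P$-invariant $\chi$ for which $d_{\chi\psi}$ is prime to $r$.

Extend $\chi$ to $P$, reduce the extension modulo $\ell$, and let $Y_1,\dots,Y_t$ be the composition factors. Put $e_i=\dim\operatorname{Hom}_L(X,Y_i)$. Each $Y_i$ is semisimple over $L$, so $\sum e_i=d_{\chi\psi}$. If $e_i\ne0$, then $\operatorname{Hom}_L(X,Y_i)$ is a projective representation of $P/L$ with class $-c_P$, and taking determinants shows that $e_ic_P=0$. Thus $d_{\chi\psi}c_P=0$, and so $c_P=0$. ∎

*Proof of Corollary 1.7.* Under the stated hypotheses, the centralizer in $\mathbf G$ of an $\ell$-element of $G$ is connected and is an $F$-stable Levi subgroup [CE, Chapter 13]. A Levi subgroup again satisfies the hypotheses. By induction on the number of generators of $Q$, the group $\mathbf L=C_{\mathbf G}(Q)$ is therefore an $F$-stable Levi subgroup. Moreover $L=C_G(Q)$ and $N_G(Q)\subset N$.

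Let $(Q,e)$ be a maximal Brauer pair for $b$, so that $Y=N_G(Q,e)/L$. The block $e$ of $\kappa L$ has a unique simple module $X$. By Külshammer's theorem [Ku], the Brauer correspondent of $b$ is Morita equivalent to a twisted group algebra of $Q\rtimes Y$. Up to sign, the twisting class is the obstruction in $H^2(Y;\kappa^\times)$ to extending $X$ to $N_G(Q,e)$. This class vanishes by Theorem 1.6. ∎

## References

[Br] J. Brough, *Characters of normalisers of $d$-split Levi subgroups in $\mathrm{Sp}_{2n}(q)$*, preprint (2022).

[BS] J. Brough and B. Späth, *On the Alperin–McKay conjecture for simple groups of type A*, J. Algebra 558 (2020).

[CE] M. Cabanes and M. Enguehard, *Representation theory of finite reductive groups*, Cambridge University Press (2004).

[CSS] M. Cabanes, A. A. Schaeffer Fry and B. Späth, *On the inductive Alperin–McKay conditions in the maximally split case*, Math. Z. 299 (2021).

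[CS1] M. Cabanes and B. Späth, *Equivariant character correspondences and inductive McKay condition for type A*, J. Reine Angew. Math. 728 (2017).

[CS2] M. Cabanes and B. Späth, *Inductive McKay condition for finite simple groups of type C*, Represent. Theory 21 (2017).

[CS3] M. Cabanes and B. Späth, *Descent equalities and the inductive McKay condition for types B and E*, Adv. Math. 356 (2019).

[DW] W. G. Dwyer and C. W. Wilkerson, *Normalizers of tori*, Geom. Topol. 9 (2005), 1337–1380.

[Ge] M. Geck, *A note on Harish-Chandra induction*, Manuscripta Math. 80 (1993).

[GHM] M. Geck, G. Hiss and G. Malle, *Towards a classification of the irreducible representations in non-describing characteristic of a finite group of Lie type*, Math. Z. 221 (1996).

[GM] M. Geck and G. Malle, *The character theory of finite groups of Lie type*, Cambridge University Press (2020).

[HL] R. B. Howlett and G. I. Lehrer, *Induced cuspidal representations and generalised Hecke rings*, Invent. Math. 58 (1980).

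[Ka] T. Kaletha, *Supercuspidal $L$-packets*, arXiv:1912.03274.

[KM] R. Kessar and G. Malle, *Local-global conjectures and blocks of simple groups*, in: Groups St Andrews 2017, Cambridge University Press (2019).

[Ku] B. Külshammer, *Crossed products and blocks with normal defect groups*, Comm. Algebra 13 (1985).

[LS] R. P. Langlands and D. Shelstad, *On the definition of transfer factors*, Math. Ann. 278 (1987).

[L1] G. Lusztig, *Characters of reductive groups over a finite field*, Ann. of Math. Studies 107 (1984).

[L2] G. Lusztig, *On the representations of reductive groups with disconnected centre*, Astérisque 168 (1988).

[R] D. Rossi, *Inductive local-global conditions and generalized Harish-Chandra theory*, preprint (2022).

[Se] J.-P. Serre, *Linear representations of finite groups*, Springer (1977).

[S1] B. Späth, *The McKay conjecture for exceptional groups and odd primes*, Math. Z. 261 (2009).

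[S2] B. Späth, *Sylow $d$-tori of classical groups and the McKay conjecture, I and II*, J. Algebra 323 (2010).

[S3] B. Späth, *Extensions of characters in type D and the inductive McKay condition, II*, Invent. Math. (2025).

[T] J. Tits, *Normalisateurs de tores. I. Groupes de Coxeter étendus*, J. Algebra 4 (1966).
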